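\documentclass[]{article}

\usepackage{amsmath,amssymb,amsfonts,amsthm,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\jp{\langle}{\rangle}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\eps}{\varepsilon}

\title{The Liouville measure and the law of the maximum for the dimer height function}
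\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the dimer model on a doubly periodic bipartite planar graph in a generic liquid phase. This covers domino and lozenge tilings of the plane of every non-frozen slope. We prove that the maximum of the height function over a domain of size $N$, recentred by $\frac{\sqrt2}{\pi}(\log N-\frac38\log\log N)$, converges in law. The limit is a Gumbel variable with two independent random shifts. One comes from the critical Liouville measure. The other is bounded, and is non-constant exactly when the slope is rational. We also prove that exponentials of the height function converge to the Liouville measure in the whole subcritical range.
\end{abstract}

\section{Introduction}
\subsection{Random tilings and the free field}

Consider a connected bipartite planar graph with bounded faces and positive edge weights. Assume that the graph, its colouring and its weights are invariant under a lattice $\Gamma$ of translations, with finite quotient. The \textit{dimer model} is a random perfect matching of this graph. The square lattice gives domino tilings, and the hexagonal lattice gives lozenge tilings.

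The ergodic Gibbs measures of the model are indexed by their slopes. We recall their description by Kenyon, Okounkov and Sheffield \cite[Sections 4 and 5]{KOS}. Absorb the magnetic field into the weights. Let $K$ be a real periodic Kasteleyn matrix, $K(\xi)$ its symbol on the torus dual to $\Gamma$, and $P(\xi)=\det K(\xi)$. We call the measure \textit{generic liquid} if $P$ has exactly two zeros $\xi_0\ne-\xi_0$, at which its differential has real rank two. Every non-integer slope in the interior of the Newton polygon has this property. In particular, so does every non-frozen slope of domino or lozenge tilings. For such a measure $\P$, the indicators $\I_e$ of distinct edges $e_j=w_jb_j$ satisfy
\begin{equation}\label{eq:kenyon}
\E\prod_{j=1}^k\I_{e_j}=\prod_{j=1}^kK(e_j)\,\det\bigl(G(b_i,w_j)\bigr)_{i,j\le k},
\end{equation}
where $G$ is the kernel with symbol $K(\xi)^{-1}$. Throughout, $\P$ is generic liquid, and linear coordinates are chosen so that $\Gamma$ has covolume one and
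\begin{equation}\label{eq:coordinates}
P(\xi_0+\xi)=\alpha(\xi_1+i\xi_2)+O(\abs{\xi}^2),\qquad \alpha\neq0.
\end{equation}

The centred \textit{height function} $h$ is defined on faces, up to an additive constant. If an edge $e$ is oriented from white to black, then the value of $h$ on its left exceeds the value on its right by $\I_e-\E\I_e$. We put $X=\sqrt2\pi h$.

Let $\Phi$ be the whole-plane Gaussian free field, with covariance $-\log\abs{z-w}$. After smoothing, $X(N\,\cdot)$ converges to $\Phi$. Results of this kind go back to Kenyon \cite{Kenyon}; see \cite{Boutillier, deTiliere} for the plane and \cite{BLR, Huang} for bounded domains. Such convergence carries no information on the high points of $h$. For the discrete Gaussian free field these are well understood. Set
\[
m_N=2\log N-\tfrac34\log\log N .
\]

\begin{theorem}[Bramson, Ding, Zeitouni \cite{BDZ}]\label{bdz}
Let $\varphi_N$ be the discrete Gaussian free field in a box of side $N$, scaled to have variance $\log N+O(1)$ at the centre. There is a positive random variable $Z$ such that the probability of $\{\max\varphi_N\le m_N+y\}$ tends to $\E\exp(-Ze^{-2y})$.
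\end{theorem}

Biskup and Louidor \cite{BL} related $Z$ to the critical Liouville measure. It is natural to ask which other random surfaces obey this law. It holds for the massive sine-Gordon field \cite{BH}. For Ginzburg--Landau fields, Belius and Wu \cite{BW} found the leading order, and Schweiger, Wu and Zeitouni \cite{SWZ} proved tightness and conjectured convergence in law. For integer-valued fields, Wirth \cite{Wirth} showed that the maximum of the rough discrete Gaussian model has order $\log N$, and Biskup and Huang \cite{BiskupHuang} obtained limit laws for its hierarchical version. We know of no limit law for the maximum of a rough integer-valued surface on a Euclidean lattice.

A related question concerns the \textit{Liouville measures}. Fix the additive constant of $\Phi$, and let $\Phi_\eps(z)$ be its average over the circle of radius $\eps$ about $z$. The limits
\[
\cM_\gamma=\lim_{\eps\to0}\eps^{\gamma^2/2}e^{\gamma\Phi_\eps}dz\quad(\abs\gamma<2),\qquad
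\cM'=\lim_{\eps\to0}\Bigl(2\log\frac1\eps-\Phi_\eps\Bigr)\eps^{2}e^{2\Phi_\eps}dz
\]
exist in probability, have no atoms and charge every open set. Moreover, $\eps^2e^{2\Phi_\eps}dz\to0$, and $\Phi_\eps(z)-2\log(1/\eps)$ is almost surely bounded above for $\eps\le1$ and $z$ in a compact set. See \cite{DS, DRSV, Powell} for the Dirichlet field, from which $\Phi$ differs locally by a harmonic function. Bourgade and Falconet \cite{BF} obtained the subcritical measures from unitary Brownian motion. For dimers, the asymptotics of Pinson \cite{Pinson} and Dub\'edat \cite{Dubedat} concern exponentials of $h$ with imaginary exponents.

\subsection{Statement of results}

Mark a point in every face, periodically, and denote a face and its marked point by the same letter. Let $D$ be a nonempty bounded open set whose boundary has zero area. Let $\bar X_N$ be the mean over $ND$ of $X$, viewed as a piecewise constant function. In the next two theorems, $\Phi$ is normalised to have mean zero over $D$.

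\begin{theorem}\label{chaos}
For every $\gamma\in(-2,2)$ there is a constant $c_\gamma>0$ such that
\[
N^{-2-\gamma^2/2}\sum_fe^{\gamma(X(f)-\bar X_N)}\delta_{f/N}\longrightarrow c_\gamma\cM_\gamma
\]
in law, for the vague topology.
\end{theorem}

\begin{theorem}\label{maximum}
There is a random variable $W$, independent of $\Phi$ and bounded away from $0$ and $\infty$, such that for every $y\in\R$
\[
\lim_{N\to\infty}\P\Bigl(\max_{f\in ND}X(f)-\bar X_N\le m_N+y\Bigr)=\E\exp\bigl(-W\cM'(D)e^{-2y}\bigr).
\]
The law of $W$ does not depend on $D$. The variable $W$ is constant if and only if the slope has an irrational coordinate.
\end{theorem}

The factor $W$ has no counterpart in Theorem \ref{bdz}. It records the position of the lattice of possible heights relative to $\bar X_N$.

Our starting point is Gorbunov's computation of the excess of the sine-$\beta$ process \cite{Gorbunov}. There, exponential moments of linear statistics are compared with Gaussian ones, with an error controlled by a higher derivative of the test function. Applied to logarithmic potentials, this comparison alone bounds fractional moments, by means of a factorisation at an intermediate scale and H\"older's inequality. We prove such a comparison for dimers, and the fractional moment argument of \cite{Gorbunov} then leads to Theorem \ref{chaos}. For Theorem \ref{maximum} we use the comparison with complex coefficients at all scales at once. The use of barriers and of the two-point estimate follows Bramson \cite{Bramson} and \cite{BDZ}. Band-limited approximations of barrier events appear in \cite{ABR}.

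\begin{remark}
We treat only measures on the whole plane, and we exclude the liquid measures for which $P$ has a node. The constant $c_\gamma$ and the law of $W$ are not computed explicitly.
\end{remark}

\section{Proof of Theorem \ref{chaos}}

Write $n=\log N$ and $\jp x=1+\abs x$. A function of the matching is \textit{local} if it depends on the edges within bounded distance of a given point. Since $G$ tends to zero at infinity, \eqref{eq:kenyon} shows that local functions at distant points are asymptotically independent. We refer to this as \textit{mixing}.

Assign a point of $\Gamma$ to each vertex, equivariantly. An edge $e$ then gives a segment from its white end $x_e$ to its black end $y_e$, and a face $f$ gives a closed polygon. Let $w_f$ be the winding number of this polygon. Since $\sum_fw_f=1$ almost everywhere, the function $\tilde h=\sum_fh(f)w_f$ differs from $h$ at each point by a bounded, centred, local function.

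For a circle $\cC$ of radius $e^t\ge1$, let $\sigma_\cC$ be the uniform probability measure on $\cC$ convolved with a fixed smooth radial bump, rescaled to radius $e^{7t/8}$. A similar thin smoothing is used in \cite{SWZ}. Put $X(\cC)=\sqrt2\pi\int\tilde h\,d\sigma_\cC$, and write $X_t(x)$ for this average when the centre is $x$. A combination $S$ of such averages is well defined if its coefficients add up to zero. Its \textit{Gaussian counterpart} $S^\Phi$ is obtained by replacing $X(\cC)$ with the average of $\Phi$ over the circle $\cC/N$.

A \textit{chain} is a sequence of circles $\cC_0,\cC_1,\dots$ bounding decreasing discs, with radii in $[1,N]$, such that any interval of length $l\ge1$ contains the logarithms of at most $10\,l^{2/3}$ of the radii. The potential of a circle is constant inside it. Hence the averages of $\Phi$ along a chain form a Brownian motion, sampled at minus the logarithms of the radii.

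Fix $M\geq1$. Take $k\le M$ chains $(\cC_{ij})_j$, let $z_i$ be the centre of the innermost circle of the $i$-th chain, and consider
\[
S=\sum_{i,j}\alpha_{ij}\bigl(X(\cC_{ij})-X(\cC_{i,j-1})\bigr)+S_{\rm mac},\qquad\abs{\alpha_{ij}}\le M.
\]
Here $S_{\rm mac}$ is \textit{macroscopic}: it is a combination of at most $M$ averages over circles of radius at least $N/M$ lying within distance $MN$ of $z_1$, with complex coefficients of modulus at most $M$ and sum zero. Let $S_t$ be the sum of the terms $(i,j)$ for which $\cC_{ij}$ has radius at most $e^t$. Let $F$ depend on the edges within distance $M$ of the points $z_i$, with $\abs F\le M$. Define
\[
\Theta=\frac{\E Fe^{S}}{\E e^{S^\Phi}},\qquad\Theta_t=\frac{\E Fe^{S_t}}{\E e^{S_t^\Phi}},\qquad\lambda_0=0.3\sqrt2 .
\]
Both main theorems rest on the following estimate.

\begin{theorem}\label{bounds}
There is an absolute constant $c_0\in(0,1/10)$ with the following property. Assume one of the two conditions:
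\begin{itemize}
\item[\rm(A)] $\abs{\Im\alpha_{ij}}\le c_0/k$ for all $i,j$;
\item[\rm(B)] the points $z_i$ are at mutual distance at least $N/M$, and $\abs{\Im\alpha_{ij}-\lambda_i}\le c_0$ for some $\lambda_i\in[-\lambda_0,\lambda_0]$.
\end{itemize}
Then $\abs\Theta\le C$ and $\abs{\Theta-\Theta_t}\le Ce^{-t/9}$ for $0\le t\le n$. If all the coefficients are real and $F\ge1/M$, then $\Theta\ge1/C$. The constant $C$ depends only on $M$ and on the model.
\end{theorem}

Theorem \ref{bounds} is proved in Section \ref{sec:szego}.

Let $\cC_N$ be the circle of radius $N$ about the origin. From now on, $\Phi$ is normalised to have mean zero over the unit circle. Let $\Phi_N$ be the family of variables $X(N\cC)-X(\cC_N)$, where $\cC$ has rational centre and radius. We identify $\Phi$ with the corresponding family of its circle averages, which determines it.

\begin{lemma}\label{clt}
The pair $(\Phi_N,\bar X_N-X(\cC_N))$ converges in law to the pair formed by $\Phi$ and its mean over $D$.
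\end{lemma}

Lemma \ref{clt} is proved in Subsection \ref{sec:circles}. Adding a constant $c$ to $\Phi$ multiplies $\cM_\gamma$ by $e^{\gamma c}$ and $\cM'$ by $e^{2c}$. So we may centre by $X(\cC_N)$ instead of $\bar X_N$, provided we prove convergence jointly with $\Phi_N$. Both theorems are unchanged under $(N,D)\mapsto(cN,D/c)$, because $\cM_\gamma$ and $\cM'$ scale with exponents $2+\gamma^2/2$ and $4$. We may therefore work in the disc $\D=\{\abs z<1/4\}$ and assume $\overline D\subset\D$. Put
\[
Y_f=X(f)-X(\cC_N),\qquad\mu_N=N^{-2-\gamma^2/2}\sum_{f\in N\D}e^{\gamma Y_f}\delta_{f/N}.
\]

\subsection{Fractional moments}

Choose $\eta\in(0,1)$ with $\kappa=2-(1+\eta)\gamma^2/2>0$. We claim that every square $Q$ of side $\eps\in[1/N,1/20]$ satisfies
\begin{equation}\label{eq:fractional}
\E\mu_N(Q)^{1+\eta}\le C\eps^{2+\eta\kappa}.
\end{equation}
The argument is that of \cite[Subsection 3.3]{Gorbunov}. For an integer $t\geq1$, let $\mathcal A_t(f)$ be the set of faces $f'\in N\D$ with $e^{t-1}<\abs{f-f'}\le e^t$. Let $\mathcal A_0(f)$ consist of those with $\abs{f-f'}\le1$. Subadditivity of $x^\eta$ gives
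\[
\Bigl(\sum_{f}e^{\gamma Y_f}\Bigr)^{1+\eta}\le\sum_{f}\ \sum_{t:\,e^t\le4\eps N}e^{\gamma Y_f}\Bigl(\sum_{f'\in\mathcal A_t(f)}e^{\gamma Y_{f'}}\Bigr)^\eta,
\]
where $f$ ranges over $N(Q\cap\D)$. Factor out the average $V=X_t(f)-X(\cC_N)$. The term $(f,t)$ becomes $\mathsf A\mathsf B^\eta$, with
\[
\mathsf A=e^{\gamma(Y_f+\eta V)},\qquad\mathsf B=\sum_{f'\in\mathcal A_t(f)}e^{\gamma(Y_{f'}-V)}.
\]
Replacing $X(f)$ by $X_0(f)$ costs a bounded factor. The Gaussian counterparts of $Y_f$ and $Y_{f'}$ then have variance $n$, and the other entries of the covariance matrix of $(Y_f,Y_{f'},V)$ equal $n-t+O(1)$. Theorem \ref{bounds} yields
\[
\E\mathsf A\le Ce^{\frac{\gamma^2}2(t+(1+\eta)^2(n-t))},\qquad\E\mathsf{AB}\le Ce^{2t}e^{\frac{\gamma^2}2(2t+(1+\eta)^2(n-t))}.
\]
By H\"older's inequality, $\E\mathsf A\mathsf B^\eta\le(\E\mathsf A)^{1-\eta}(\E\mathsf{AB})^\eta$. Summing over the $O(\eps^2N^2)$ faces and normalising, we get $\E\mu_N(Q)^{1+\eta}\le C\eps^2\sum_te^{-\eta\kappa(n-t)}$. This proves \eqref{eq:fractional}.

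\subsection{Identification of the limit}

Let $k\in\{1,2\}$, and let $\chi\ge0$ be continuous with compact support in the set of $k$-tuples of distinct points of $\D$. Let $S_N$ be a fixed real finite combination of coordinates of $\Phi_N$. For $(f_i/N)$ in the support of $\chi$, apply Theorem \ref{bounds} to the chains formed by $\cC_N$ and the circles of radii $e^t$ and $1$ about $f_i$. Take $\alpha_{ij}=\gamma$, $S_{\rm mac}=S_N$ and $F=\prod_ie^{\gamma(X(f_i)-X_0(f_i))}$. By mixing, $\Theta_{t-1}$ factorises as $N\to\infty$. Thus
\[
\Theta=\prod_{i\le k}c_t(f_i)+O(e^{-t/9})+o(1),\qquad c_t(f)=e^{-\gamma^2t/2}\,\E e^{\gamma(X(f)-X_t(f))}.
\]
Since $\Theta$ does not depend on $t$, the case $k=1$ shows that $c_t(f)$ converges to a positive periodic function $c(f)$. Let $c_\gamma$ be its sum over a fundamental domain. Summing over the faces and using the Girsanov formula for $\cM_\gamma$, we obtain
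\[
\E\bigl[e^{S_N}\mu_N^{\otimes k}(\chi)\bigr]\to c_\gamma^k\,\E\bigl[e^{S^\Phi}\cM_\gamma^{\otimes k}(\chi)\bigr].
\]
Convergence of Laplace transforms implies weak convergence, so $e^{S_N}$ may be replaced by any bounded continuous function of $\Phi_N$.

Let $(\Phi,\mu)$ be a subsequential limit of $(\Phi_N,\mu_N)$. By \eqref{eq:fractional}, the masses of $\mu_N$ are uniformly integrable, so the case $k=1$ gives $\E[\mu\mid\Phi]=c_\gamma\cM_\gamma$. The case $k=2$ and Fatou's lemma give $\E[\mu^{\otimes2}\mid\Phi]\le c_\gamma^2\cM_\gamma^{\otimes2}$ off the diagonal. Summing \eqref{eq:fractional} over a cover by $O(\eps^{-2})$ open squares and letting $\eps\to0$ shows that $\mu$ has no atoms. Hence the diagonal is $\mu^{\otimes2}$-null, and the conditional variance of $\mu(\chi)$ given $\Phi$ vanishes for every test function $\chi\geq0$. Therefore $\mu=c_\gamma\cM_\gamma$, and Theorem \ref{chaos} is proved.

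\section{Proof of Theorem \ref{maximum}}

From now on $\gamma=m_N/n$, and $N$ is so large that $\gamma\ge3/2$. Let $t_*$ be a large constant, to be fixed in Subsection \ref{sec:correlations}. Put $T=n-t_*$ and $d(s)=\min(s,T-s)$. Let $\cT$ consist of the numbers $2j^{3/2}$ and $T-2j^{3/2}$ with $j\ge0$ and $2j^{3/2}\le T/2-1$. The gaps of $\cT$ have lengths between $2$ and $C(1+d)^{1/3}$.

The \textit{chain of a face} $f\in N\D$ consists of $\cC_N$ and the circles of radii $Ne^{-s}$, $s\in\cT\setminus\{0\}$, about $f$. Define
\[
B_f(0)=0,\qquad B_f(s)=X_{n-s}(f)-X(\cC_N)-\gamma s,\qquad u_f=X(f)-X(\cC_N)-m_N.
\]
Then $\delta_f=u_f-B_f(T)$ is a bounded local function. Fix a face $f_0$, and let $U_N$ be the class of $u_{f_0}$ in $\R/\sqrt2\pi\Z$. Since the indicators $\I_e$ are integers,
\begin{equation}\label{eq:lattice}
u_f\equiv U_N+\beta_f\pmod{\sqrt2\pi}
\end{equation}
for deterministic offsets $\beta_f$. Translation by a basis vector of $\Gamma$ changes $\beta_f$ by $\sqrt2\pi$ times a coordinate of the slope, up to sign.

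Theorem \ref{bounds} sees only low frequencies, so we blur the walks. Let $\varpi_1$ be the probability density proportional to the convolution of $y^{-40}\sin^{40}(y/40)$ with $\I_{[-1,1]}$, and let $\varpi_\tau(y)=\tau\varpi_1(\tau y)$. Then $\varpi_1\asymp\jp y^{-40}$, and the Fourier transform of $\varpi_\tau$ is supported in $[-\tau,\tau]$. Take $\tau=c_0/30$, and add to each increment of each walk $B_f$ an independent variable with density $\varpi_\tau$. We call these variables the \textit{noise}.

For $s<T/2$, let $\hat B_f(s)$ be the sum of the perturbed increments over $[0,s]$. For $s>T/2$, let it be minus their sum over $[s,T]$. The noise part $\zeta(s)$ of this sum has $O(\jp{d(s)}^{2/3})$ terms. Hence $\E\abs{\zeta(s)}^{36}\le C\jp{d}^{12}$, and $\E[\abs{\zeta(s)}^4;\abs{\zeta(s)}>d^{2/5}]\le C\jp d^{-4/5}$, which is summable over $\cT$. So there is a function $\Xi_f\ge1$ of the noise such that
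\begin{equation}\label{eq:noise}
\abs{\hat B_f(s)-B_f(s)}\le\Xi_f+\abs{B_f(T)}+d(s)^{2/5},\qquad\E\Xi_f^4\le C.
\end{equation}

Fix integers $L\ge1$ and $R\ge0$. Call $f$ \textit{good} if
\begin{equation}\label{eq:good}
-2d(s)\le\hat B_f(s)\le-2d(s)^{2/5}\quad\text{for all }s\in\cT\text{ with }d(s)\ge L.
\end{equation}
Call $f$ an \textit{$R$-maximum} if it is the highest face within distance $R$, ties being broken lexicographically. Let $\Pi_N^{L,R}$ be the point process on $\D\times\R$ formed by the pairs $(f/N,u_f)$, where $f$ is a good $R$-maximum. We need three statements about these objects.

\begin{lemma}\label{localisation}
For $A\geq1$ we have $\P(\max_{f\in N\D}u_f>A)\le Ce^{-A}$. If $y\in\R$ and the face $f^*\in N\D$ is a function of the matching, then
\[
\lim_{L\to\infty}\limsup_{N\to\infty}\P(u_{f^*}\ge y,\ f^*\text{ is not good})=0.
\]
\end{lemma}

\begin{lemma}\label{upper}
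Fix $L$ and $k$.
\begin{itemize}
\item[\rm(i)] If $f_1,\dots,f_k$ are at mutual distance at least $\eps N$, then for all integers $l_i$
\[
\E\Bigl[\prod_ie^{\gamma u_{f_i}}\I\{f_i\text{ good},\ u_{f_i}\in[l_i,l_i+1]\}\Bigm|\text{noise}\Bigr]\le C_\eps N^{-2k}\prod_i(\Xi_{f_i}+\abs{l_i})^3.
\]
The same bound holds for the Gaussian counterparts, with $B_f^\Phi(T)$ in place of $u_f$. It also holds, uniformly in $x$, if some of the chains are translated as a whole by $x\in\Gamma$, $\abs x\ge3N$.
\item[\rm(ii)] Call $f$ $A$-good if it is good and $\Xi_f+\abs{u_f}\le A$. For disjoint compact sets $Q_i\subset\D$, the product over $i\leq k$ of the numbers of $A$-good faces in $NQ_i$ is bounded in $L^2$. The expected number of pairs of $A$-good faces at distance between $R$ and $\eps N$ tends to zero as $R\to\infty$ and $\eps\to0$, uniformly in $N$.
\end{itemize}
\end{lemma}

Lemmas \ref{localisation} and \ref{upper} are proved in Subsection \ref{sec:upper}.

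\begin{proposition}\label{correlations}
For all large $L$ and all $R$, there are a $\Phi$-measurable measure $\Lambda^L\le\cM'$ and a deterministic $\sqrt2\pi$-periodic Radon measure $\nu_{L,R}$ on $\R$ with the following properties.
\begin{itemize}
\item In every subsequential limit $(\Phi,U,\Pi^{L,R})$ of $(\Phi_N,U_N,\Pi_N^{L,R})$, the variable $U$ is uniform and independent of $\Phi$, and
\[
\E\Bigl[\prod_{i=1}^k\Pi^{L,R}(\chi_i\otimes a_i)\Bigm|\Phi,U\Bigr]=\prod_{i=1}^k\Lambda^L(\chi_i)\int a_i(u)e^{-2u}\,\nu_{L,R}(du-U)
\]
for all $a_i\in C_c(\R)$ and all $\chi_i\in C_c(\D)$ with disjoint supports.
\item As $L\to\infty$, $\Lambda^L(D)\to\cM'(D)$ in probability.
\item The measure $\nu_{L,0}$ is nonzero. If the slope has an irrational coordinate, then $\nu_{L,R}$ is a multiple of Lebesgue measure. Otherwise it is carried by the finitely many classes $\beta_f$.
\end{itemize}
\end{proposition}

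Proposition \ref{correlations} is proved in Subsections \ref{sec:intensity} and \ref{sec:correlations}.

Let $u^*_N=\max_{f\in ND}u_f$. By Lemma \ref{upper}(i), we may pass to a subsequence along which $\Phi_N$, $U_N$, $u_N^*$ and all the processes $\Pi_N^{L,R}$ converge jointly, with $u^*\in[-\infty,\infty]$. As $R$ grows, $\Pi^{L,R}$ decreases to a point process $\Pi^L$, and so $\nu_{L,R}$ decreases to a measure $\nu_L$. The identity of Proposition \ref{correlations} passes to this limit.

Distinct $R$-maxima are more than $R$ apart. By the two parts of Lemma \ref{upper}, no two points of $\Pi^L$ have the same first coordinate. Also, $\Lambda^L$ has no atoms. Hence, given $(\Phi,U)$, the factorial moments of $\Pi^L(D\times(y,\infty))$ are the powers of
\[
\Lambda^L(D)e^{-2y}w_L(y-U),\qquad\text{where}\quad w_L(x)=\int_{(0,\infty)}e^{-2v}\,\nu_L(x+dv).
\]
This number of points is therefore conditionally Poisson.

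Let $f^*$ be the highest face in $ND$. It is an $R$-maximum unless it is within distance $R$ of $N\partial D$. By Lemma \ref{upper}(i), the probability of finding there a good face with $u_f\geq y$ tends to zero. The sets $\partial D\times\R$ and $\D\times\{y\}$ are almost surely not charged by $\Pi^{L,R}$, by the same lemma and the uniformity of $U$. Let $y$ not be an atom of $u^*$. Lemma \ref{localisation} now shows that the events $\{u^*\le y\}$ and $\{\Pi^{L,R}(D\times(y,\infty))=0\}$ differ by a probability that tends to zero as $L\to\infty$, uniformly in $R$. Therefore
\begin{equation}\label{eq:final}
\P(u^*\le y\mid\Phi,U)=\lim_{L\to\infty}\exp\bigl(-\Lambda^L(D)e^{-2y}w_L(y-U)\bigr)\quad\text{in }L^1.
\end{equation}

The function $w_L$ is comparable to the mass of $\nu_L$ per period. These masses are bounded, since otherwise \eqref{eq:final} would give $u^*=+\infty$, against Lemma \ref{localisation}. Fix a limit point $\nu$ of the measures $\nu_L$, and let $w$ be the corresponding function. This choice does not depend on the subsequence of $N$. If $\nu$ were zero, then $u^*=-\infty$ almost surely. This is impossible, because $\Pi^{L,0}$ charges $D\times\R$ with positive probability. So $w$ is bounded away from $0$ and $\infty$. Averaging \eqref{eq:final} over $U$, we obtain
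\[
\P(u^*\le y\mid\Phi)=\E\bigl[\exp\bigl(-W\cM'(D)e^{-2y}\bigr)\bigm|\Phi\bigr],\qquad W=w(U).
\]
This determines the limit of $(\Phi_N,u_N^*)$, and Lemma \ref{clt} allows us to return to the centring $\bar X_N$. If $\nu$ is a multiple of Lebesgue measure, then $w$ is constant. If $\nu$ is carried by finitely many classes, then $w'=2w$ between its atoms, and $W$ is not constant. Theorem \ref{maximum} is proved.

\section{The properties of the walks $B_f$}

We use the following estimates for a standard Brownian motion $B$ on an interval $[0,T]$, $T\ge1$, where $d(s)=\min(s,T-s)$. For $u\ge1$, call a finite set of times containing $0$ and $T$ \textit{$u$-dense} if it has at most ten points in any unit interval, and each of its gaps has length at most $u+\min d^{2/5}$, the minimum being taken over the gap.

\begin{lemma}\label{ballot}
Let $\mathcal B$ be the event that $\abs{B_T}\le u$ and $B\le u+3d^{2/5}$ on a given $u$-dense set.
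\begin{itemize}
\item[\rm(a)] $\P(\mathcal B)\le Cu^3T^{-3/2}$.
\item[\rm(b)] The probability that $\mathcal B$ holds and $B_s\notin[-d(s)^{3/5},-d(s)^{9/20}]$ for some real $s$ with $d(s)\ge L$ is at most $\epsilon(u,L)T^{-3/2}$, where $\epsilon(u,L)\to0$ as $L\to\infty$, uniformly for bounded $u$.
\item[\rm(c)] Let $q\in\cT$, $v,v'\in[q^{3/7}/2,2q]$ and $\abs{b}\le4d^{2/5}$. A Brownian bridge from $-v$ at time $q$ to $-v'$ at time $T-q$ stays below the function $b$ at the times of $\cT$ with probability $(1+o(1))2vv'/T$. The error is uniform, as $T\to\infty$ and then $q\to\infty$.
\item[\rm(d)] Let a set $\cT'\subset[0,q]$ satisfy the definition of $u$-density on $[0,q]$ with $s$ in place of $d(s)$. Then $\E[u+1-B_q;\,B\le u\text{ on }\cT']\le Cu^3$.
\end{itemize}
\end{lemma}

Lemma \ref{ballot} is proved in Section \ref{sec:brownian}.

\subsection{Comparison with the free field}

The next lemma turns Theorem \ref{bounds} into an identity that applies to events of arbitrarily small probability.

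\begin{lemma}\label{deconvolution}
In the setting of Theorem \ref{bounds}, let the vector $Y$ list some of the increments of the chains and some of their $k$ total increments. Assume that $S+i\theta\cdot Y$ satisfies {\rm(A)} or {\rm(B)} for all complex $\theta$ with $\abs{\theta_l}\le12\tau$. Let $\zeta$ be an independent vector with independent coordinates of density $\varpi_\tau$. Then there is a function $\cR$ such that, for every bounded Borel function $\psi$,
\[
\E\bigl[Fe^S\psi(Y+\zeta)\bigr]=\E\bigl[e^{S^\Phi}\psi(Y^\Phi+\zeta)\cR(\zeta)\bigr].
\]
Moreover, $\abs\cR\le C$ and $\abs{\cR-\cR_t}\le Ce^{-t/10}$ for $t\le n$. Here $\cR_t$ is defined by
\[
\E\bigl[\cR_t(\zeta)e^{i\theta\cdot\zeta}\bigr]=\Theta_t(\theta)\,\E e^{i\theta\cdot\zeta},
\]
and $\Theta_t(\theta)$ is the ratio $\Theta_t$ for $S+i\theta\cdot Y$, written as a combination of increments.
\end{lemma}

\begin{proof}
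For real $y$ and complex $w$ we have $\abs{\varpi_1(y+w)}\le Ce^{2\abs w}\varpi_1(y)$. Cauchy's estimate on a circle of radius $m/2$, followed by scaling, gives $\abs{\varpi_\tau^{(m)}}\le C(6\tau)^m\varpi_\tau$.

Let $\Psi$ be analytic on the polydisc of radius $12\tau$ and depend on $p$ of the variables. Expand it in its Taylor series. Multiplying the Fourier transform of $\prod\varpi_\tau$ by a monomial amounts to differentiating this density. Hence $\Psi(\theta)\E e^{i\theta\cdot\zeta}=\E[r(\zeta)e^{i\theta\cdot\zeta}]$ for a function $r$ with $\abs r\le(2C)^p\sup\abs\Psi$.

Apply this to the terms of $\Theta=\Theta_0+\sum_{t<\lfloor n\rfloor}(\Theta_{t+1}-\Theta_t)+(\Theta-\Theta_{\lfloor n\rfloor})$. The term of index $t$ depends on $O(\jp t^{2/3})$ variables and is $O(e^{-t/9})$. This gives $\cR$ and the two bounds. The two sides of the asserted identity are integrals of $\psi$ against finite measures with the same Fourier transform.
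\end{proof}

For a general chain, let $s\in[0,T_i]$ be the logarithm of the ratio of the first radius to the current one. Let $B_i(s)$ be the increment of $X$ from the first circle to the current one, minus $\gamma s$, and put $d_i(s)=\min(s,T_i-s)$.

\begin{lemma}\label{transfer}
For any $k$ chains and any Borel set $\mathcal P$ of $k$-tuples of paths,
\[
\E\bigl[e^{\gamma\sum B_i(T_i)};\,(B_i)\in\mathcal P\bigr]\le C\,\E\bigl[e^{\gamma\sum B_i^\Phi(T_i)};\,\exists(b_i)\in\mathcal P:\ \abs{B_i^\Phi-b_i}<\Xi'_i+2d_i^{2/5}\bigr].
\]
Here the variables $\Xi_i'\geq1$ are independent of each other and of $\Phi$, and their fourth moments are bounded in terms of $k$.
\end{lemma}

\begin{proof}
Use Lemma \ref{deconvolution} with bandwidth $c_0/(30k)$, where $Y$ lists all increments and all total increments. Rebuild each position from the perturbed coordinates, starting from the nearer end of the time interval. As in \eqref{eq:noise}, the error is at most $d_i^{2/5}$ plus a variable with bounded fourth moment. With probability at least $1/2$, these $k$ variables are less than a constant $C_1$. So the left side is at most twice the weight of the event that the rebuilt paths are within $C_1+d_i^{2/5}$ of $\mathcal P$. Now pass to the Gaussian side and use $\abs\cR\le C$.
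\end{proof}

The weight $e^{\gamma B_i^\Phi(T_i)}$ has mean $e^{-\gamma^2T_i/2}$ and turns $B_i^\Phi$ into a standard Brownian motion. Since $\gamma^2/2=2-\frac{3\log n}{2n}+o(1/n)$, we have
\begin{equation}\label{eq:gamma}
e^{-\gamma^2t/2}t^{-3/2}\le Ce^{-2t}\quad(1\le t\le n),\qquad e^{-\gamma^2n/2}n^{-3/2}\sim N^{-2}.
\end{equation}
Suppose that the walks $B_i^\Phi$ are independent, $T_i\geq1$ and $\abs{v_i}+1\le u_i$. Lemmas \ref{transfer} and \ref{ballot}(a) then give
\begin{multline}\label{eq:ballot}
\P\bigl(\text{for all }i:\ B_i(T_i)\in[v_i,v_i+1],\ B_i\le u_i+d_i^{2/5}\text{ on a given $u_i$-dense set}\bigr)\\
\le C\prod_iu_i^3e^{-\gamma v_i-2T_i}.
\end{multline}
Independence will always come from the following fact. The increments of $\Phi$ between concentric circles in a disc are independent of all differences of averages over circles that avoid the interior of that disc.

\subsection{Upper bounds: proof of Lemmas \ref{localisation} and \ref{upper}}\label{sec:upper}

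\begin{proof}[Proof of Lemma \ref{localisation}]
For each $s\in\cT\setminus\{0\}$, insert into the chain of $f$, at time $s-1$, the circle of radius $Ne^{1-s}$ centred at the point of $Ne^{-s}\Z^2$ nearest to $f$. The result is again a chain. Call the inserted times, together with $T$, the \textit{grid times}. As $f$ varies, the circles at the grid times up to $\sigma$ form only $O(e^{2\sigma})$ different sequences.

Suppose that $B_f(\sigma)>A+d(\sigma)^{2/5}$ for some face and some grid time, and take the first such time for that face. Apply \eqref{eq:ballot} to the grid circles up to $\sigma$, with $u=v+d(\sigma)+C$. The probability of our supposition is at most
\[
C\sum_\sigma\ \sum_{v\ge A+d(\sigma)^{2/5}-1}(v+d(\sigma)+C)^3e^{-\gamma v}\le Ce^{-A}.
\]
Since $\delta_f$ is bounded, the first claim follows.

Next, count the faces that have $u_f\ge y$, satisfy $B_f\le A+d^{2/5}$ at all grid times, and violate
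\begin{equation}\label{eq:repulsion}
-d(s)\le B_f(s)\le-4d(s)^{2/5}
\end{equation}
at some $s\in\cT$ with $d(s)\ge L$. Apply Lemma \ref{transfer} to the enlarged chain. Use Lemma \ref{ballot}(b) for bounded $\Xi'$ and Lemma \ref{ballot}(a) for large $\Xi'$. By \eqref{eq:gamma}, the expected number of such faces tends to zero as $L\to\infty$, uniformly in $N$. Finally, $f^*$ is independent of the noise, so $\Xi_{f^*}$ is tight. For large $L$, the bounds \eqref{eq:repulsion} and \eqref{eq:noise} then imply \eqref{eq:good} with probability close to one.
\end{proof}

\begin{proof}[Proof of Lemma \ref{upper}]
(i) Fix $s_*=2j^{3/2}\ge L$ with $e^{-s_*}<\eps/3$. Delete the times in $(0,s_*)$ and apply Lemma \ref{transfer}. The increments of the Gaussian walks after time $s_*$ are independent of each other and of the values at time $s_*$. Apply Lemma \ref{ballot}(a) to each of them, with
\[
u=C\bigl(\Xi_{f_i}+\Xi_i'+\abs{l_i}+\abs{B_{f_i}^\Phi(s_*)}\bigr).
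\]
The values $B_{f_i}^\Phi(s_*)$ have bounded exponential moments, and \eqref{eq:gamma} gives the claim. The argument covers the Gaussian and the translated versions.

(ii) Choose $s_*$ as above, with $\eps$ the least distance between the sets $Q_i$. After subdividing, we may assume that each $Q_i$ has diameter at most $e^{-s_*-2}$. An $A$-good face satisfies $B_f\le C-d^{2/5}$ at the times with $d\ge L$. For $\sigma\in\cT\cap[L,T-L]$, the increment $v$ of its walk over $[\sigma,T]$ is therefore at least $d(\sigma)^{2/5}-C$. We apply \eqref{eq:ballot} to such pieces of walks, with $u=\abs v+d(\sigma)+C$. After summation over $v$, each piece contributes a factor
\begin{equation}\label{eq:piece}
CN^{-2}\exp\bigl(2\sigma-d(\sigma)^{2/5}\bigr).
\end{equation}

In each $NQ_i$ take two faces $f,f'$, at distance $Ne^{-s}$. Let $\sigma$ be the first time of $\cT$ after $s+2$. If there is no such time in $[0,T-L]$, then there are $O(1)$ choices of $f'$; we ignore $f'$ and use only the piece of $f$ that starts at $s_*$. Otherwise we also use the piece of $f'$ that starts at $\sigma$, and we delete from the piece of $f$ the times within distance $1$ of $s$. The remaining circles of $f$ avoid the disc of $f'$, so all the Gaussian pieces are independent.

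There are $O(N^4e^{-2m})$ pairs with $s\in[m,m+1]$, and $\sigma-m\le C\jp{d(m)}^{1/3}$. By \eqref{eq:piece}, these pairs contribute at most $C\exp(-d(m)^{2/5}/2)$. Summation over $m$ gives both claims.
\end{proof}

\subsection{The measure $\Lambda^L$}\label{sec:intensity}

Put $b_z(s)=\Phi_{e^{-s}}(z)-2s$, and let $q\geq L$ range over the numbers $2j^{3/2}$. Let $\pi_q(z)$ be the probability, over the noise alone, that the perturbed walk built from $b_z$ satisfies \eqref{eq:good}, with $d(s)=s$, at the times in $[L,q]$. The function $\pi_q$ is continuous and decreases to a limit $\pi_\infty$. Define
\[
\Lambda_q(z)=\abs{b_z(q)}\,\I\{q^{3/7}\le-b_z(q)\le q\}\,e^{2b_z(q)+2q}\,\pi_q(z),\qquad\Lambda^L=\pi_\infty\cM'.
\]

\begin{lemma}\label{intensity}
If $\chi_i\in C_c(\D)$ have disjoint supports, then $\prod_i\int\chi_i\Lambda_q\,dz\to\prod_i\Lambda^L(\chi_i)$ in $L^1$ as $q\to\infty$. Moreover, $\Lambda^L(D)\to\cM'(D)$ in probability as $L\to\infty$.
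\end{lemma}

\begin{proof}
On the event $\{\sup_{z\in\D,s\geq2}b_z(s)\le A\}$, whose probability tends to one with $A$, the measures
\[
(A-b_z(q))\,\I\{b_z\le A\text{ on }[2,q]\}\,e^{2b_z(q)+2q}\,dz
\]
converge to $\cM'$. Under this weight, $A-b_z$ is a three-dimensional Bessel process on $[2,q]$. Such a process eventually stays between $s^{9/20}$ and $s^{3/5}$. Consider the pairs ($z$, noise) that violate \eqref{eq:good} at some time in $[q',q]$, or violate $q^{3/7}\le-b_z(q)\le q$. Their expected mass thus tends to zero as $q'\to\infty$, uniformly in $q\ge q'$. Since $\pi_{q'}$ is continuous, it follows that $\Lambda_q\,dz\to\pi_\infty\cM'$ in probability. Taking $q'=L$ gives the second claim.

For uniform integrability, repeat the proof of Lemma \ref{upper} on $[0,q]$, with Lemma \ref{ballot}(d) in place of Lemma \ref{ballot}(a). Part (i) shows that the noises with some $\Xi>A$ contribute $O(1/A)$ in $L^1$. In part (ii), a piece that starts at $\sigma\le q$ now contributes $C\exp(2\sigma-\sigma^{2/5})$. For two points closer than $e^{2-q}$, bound the density at one of them by $C\exp(2q-q^{2/5})$. Hence the remaining part of the product is bounded in $L^2$.
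\end{proof}

\subsection{Correlation functions: proof of Proposition \ref{correlations}}\label{sec:correlations}

Let $k\ge0$ and $j_0\in\Z$, and let $S_N$ be a fixed real finite combination of coordinates of $\Phi_N$. Put
\[
\cO=e^{iS_N+i\sqrt2j_0U_N}\prod_{i=1}^k\Pi_N^{L,R}\bigl(\chi_i\otimes e^{\gamma u}a_i\bigr).
\]
Let $\cO_A$ be the same expression with only $A$-good faces counted. If $\sup\jp u^{10}\abs{a_i}\le1$, then Lemma \ref{upper} gives
\begin{equation}\label{eq:truncation}
\E\abs\cO\le C,\qquad\E\abs{\cO-\cO_A}\le C/A,\qquad\E\abs{\cO_A}^2\le C_A.
\end{equation}
In particular, $\cO$ is uniformly integrable. For the first assertion of the proposition it is therefore enough to find $\nu=\nu_{L,R}$ such that
\begin{equation}\label{eq:goal}
\E\cO\to\E\Bigl[e^{iS^\Phi+i\sqrt2j_0U}\prod_i\Lambda^L(\chi_i)\int a_i(u)\,\nu(du-U)\Bigr],
\end{equation}
with $U$ uniform and independent of $\Phi$.

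By \eqref{eq:truncation} and approximation, we may assume that $a_i(u)=\int\hat a_i(\lambda)e^{i\lambda u}d\lambda$ with $\hat a_i\in C_c^\infty$. By a partition of unity, we may assume that each index $i$ is of one of two types:
\begin{itemize}
\item \textit{resonant}: $a_i=e^{i\sqrt2j_iu}a_i^0$, where $j_i\in\Z$ and $\hat a_i^0$ is supported in $(-\lambda_0,\lambda_0)$;
\item \textit{non-resonant}: $\hat a_i$ is supported within $\tau$ of a point $\lambda_i\in[\lambda_0,\sqrt2-\lambda_0]+\sqrt2\Z$.
\end{itemize}
If all indices are resonant, call $j=j_0+\sum j_i$ the \textit{charge}. Write $\nu(du)=\sum_l\hat\nu(l)e^{-i\sqrt2lu}du$. The right side of \eqref{eq:goal} vanishes unless all indices are resonant and $j=0$. In that case it equals
\begin{equation}\label{eq:neutral}
\E\Bigl[e^{iS^\Phi}\prod_i\Lambda^L(\chi_i)\Bigr]\prod_i\hat\nu(j_i)\int a_i^0.
\end{equation}

\textbf{Passage to the free field}

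Fix faces $f_i$ with $\chi_i(f_i/N)\ne0$, and assume that all indices are resonant. We study
\[
I=\E\Bigl[e^{iS_N}\prod_ie^{\gamma u_{f_i}}a_i^0(u_{f_i})\,\I\{f_i\text{ is a good $R$-maximum}\}\Bigr].
\]
Insert the Fourier integrals of the functions $a_i^0$. Apply Lemma \ref{deconvolution}, in case (B), to the chains of the faces and their increments, with
\[
\alpha_{ij}=\gamma+i\lambda_i,\qquad F=\prod_ie^{(\gamma+i\lambda_i)\delta_{f_i}}\,\I\{f_i\text{ is an $R$-maximum}\}.
\]
Number the noise variables $\zeta_i$ of the $i$-th chain from the end $T$. For fixed $t$, the function $\Theta_t$ involves only local functions at the faces $f_i$. By mixing, it factorises as $N\to\infty$, and then so does $\cR_t$. Letting $t\to\infty$, we find
\[
\cR=\prod_i\cR_{f_i}(\lambda_i,\zeta_i)+o(1).
\]
This holds uniformly in the noise and in complex $\lambda_i$ with $\abs{\Re\lambda_i}<\lambda_0$, $\abs{\Im\lambda_i}<1$. The function $\cR_f$ is bounded and analytic in $\lambda$, and it depends only on $R$ and on the class of $f$ modulo $\Gamma$. Put
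\[
\tilde a_i(u,\zeta)=\int\hat a_i^0(\lambda)e^{i\lambda u}\cR_{f_i}(\lambda,\zeta)\,d\lambda.
\]
Integration by parts gives $\abs{\tilde a_i}\le C\jp u^{-10}$, and the same decay for the error term. With Lemma \ref{upper}(i), and writing $B_i=B_{f_i}^\Phi$, we get
\begin{equation}\label{eq:gaussian}
I=\E\Bigl[e^{iS^\Phi}\prod_ie^{\gamma B_i(T)}\,\tilde a_i(B_i(T),\zeta_i)\,\I\{\hat B_i\text{ satisfies }\eqref{eq:good}\}\Bigr]+o(N^{-2k}).
\end{equation}

We can now fix $t_*$. Take $k=1$, $R=0$ and $\lambda=0$. Append the unit circle about $f$ to the chain, with coefficient $\gamma$ and no noise, and replace $F$ by $e^{\gamma(X(f)-X_0(f))}$. This multiplies $\cR$ by a positive constant, and it makes the constants of Theorem \ref{bounds} and Lemma \ref{deconvolution} independent of $t_*$. The function $\cR_{t_*-1}$ is now a constant, at least $1/C$. We choose $t_*$ so large that $\abs{\cR-\cR_{t_*-1}}\le1/(2C)$. Then, for $R=0$, the real function $\cR_f(0,\cdot)$ is bounded below by a positive constant.

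\textbf{Zero charge}

Here $o(1)$ refers to the limit $N\to\infty$ followed by $q\to\infty$, where $q$ is one of the numbers $2j^{3/2}$. Let $D_i$ be the disc of radius $e^{-q}$ about $f_i/N$. We may assume that $D_i$ meets no circle of $S^\Phi$ and no rescaled circle of another chain. Indeed, the other tuples form a proportion $o(1)$, and Lemma \ref{upper}(i) applies to them.

Put $v_i=-B_i(q)$ and $v_i'=B_i(T)-B_i(T-q)$. Apply Lemma \ref{ballot}(a) and (b) after time $s_*$, as in the proof of Lemma \ref{upper}(i). At a cost $o(N^{-2k})$, we may impose in \eqref{eq:gaussian} the conditions
\[
\Xi_{f_i}+\abs{B_i(T)}\le q^{2/5},\qquad v_i,v_i'\in[q^{3/7},q],
\]
and we may drop the lower bound in \eqref{eq:good} at the times with $d>q$.

Condition on the field outside the discs $D_i$. This determines $S^\Phi$ and the walks up to time $q$. After the exponential change of measure, the walks continue as independent Brownian motions. Condition further on the noise and on the increments over $[T-q,T]$. Then $B_i(T)$ has density $(1+o(1))(2\pi n)^{-1/2}$ on the allowed range. Given its value, the constraints between $q$ and $T-q$ hold with probability $(1+o(1))2v_iv_i'/n$, by Lemma \ref{ballot}(c).

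We have $\int\tilde a_i(u,\zeta)du=\cR_{f_i}(0,\zeta)\int a_i^0$. Lemma \ref{ballot}(d) lets us remove the restriction on $\Xi_{f_i}+\abs{B_i(T)}$ again. With \eqref{eq:gamma}, we arrive at
\begin{equation}\label{eq:asymptotics}
N^{2k}I=\E\Bigl[e^{iS^\Phi}\prod_i\Lambda_q(f_i/N)\Bigr]\prod_ic_q(f_i)\int a_i^0+o(1),
\end{equation}
where
\[
c_q(f)=\sqrt{2/\pi}\,e^{2t_*}\,\E\bigl[\cR_f(0,\zeta)\,v'\,\I_{\mathcal G_q}\bigr].
\]
In this formula $-v'$ is the value at time $q$ of the reversed walk $s\mapsto B(T-s)-B(T)$, which is a standard Brownian motion. The event $\mathcal G_q$ requires that $v'\in[q^{3/7},q]$ and that the perturbed reversed walk satisfy \eqref{eq:good} up to time $q$.

By Lemma \ref{ballot}(d), the numbers $c_q(f)$ are bounded. Fix a sequence of values of $q$ along which they converge, to $c(f)$ say. Let $\nu$ be the periodic measure with
\[
\hat\nu(l)=\lim_{N\to\infty}N^{-2}\sum_{f\in[0,N]^2}c(f)e^{i\sqrt2l\beta_f}.
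\]
Up to normalisation, it is the sum of $c(f)\delta_{\beta_f}$ over a fundamental domain, averaged over the closed subgroup of $\R/\sqrt2\pi\Z$ generated by $\sqrt2\pi$ times the coordinates of the slope. So it has the form stated in the proposition.

If $j=0$, then by \eqref{eq:lattice} the variable $U_N$ cancels from $\cO$, and $\E\cO$ is the sum of $I\prod_i\chi_i(f_i/N)e^{i\sqrt2j_i\beta_{f_i}}$ over all tuples. By \eqref{eq:asymptotics} and Lemma \ref{intensity}, this sum converges to \eqref{eq:neutral}.

For large $L$, the Bessel process argument of Lemma \ref{intensity} shows that $\E[v'\I_{\mathcal G_q}]$ is bounded below. Hence $c(f)>0$ when $R=0$, and $\nu_{L,0}\ne0$. For general $R$, the positivity of $\nu$ will follow from \eqref{eq:goal} with $k=1$.

\textbf{Averaging over translations}

In the remaining cases we must show that $\E\cO\to0$. Let $\cO^x$ be the translate of $\cO$ by $x\in\Gamma$. We prove below that, if $\abs x/N$ tends to a large constant $H$, then
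\begin{equation}\label{eq:decorrelation}
\limsup_{N\to\infty}\,\abs[\big]{\E\,\cO\overline{\cO^x}}\le C/H,
\end{equation}
with $C$ independent of $H$. By Lemma \ref{upper}(i), replacing $\cO$ by $\cO_A$ changes the left side by at most $C/A$, uniformly in $x$. The mean of $p$ translates of $\cO_A$ has the same expectation as $\cO_A$. Take translates at mutual distance at least $HN$, and apply the Cauchy--Schwarz inequality. By \eqref{eq:truncation},
\[
\limsup_{N\to\infty}\abs{\E\cO_A}^2\le C_A/p+C/A+C/H.
\]
Letting $p,H\to\infty$ and then $A\to\infty$ gives $\E\cO\to0$.

The point of this doubling is that, by \eqref{eq:lattice}, $e^{i\sqrt2(U_N-U_N^x)}$ is a deterministic phase times $e^{i\sqrt2(X(\cC_N+x)-X(\cC_N))}$, and the last exponent is macroscopic.

\textbf{Nonzero charge}

Suppose that all indices are resonant and $j\ne0$. Apply \eqref{eq:gaussian} to each $2k$-tuple in $\E\,\cO\overline{\cO^x}$, with the additional macroscopic term $\sqrt2j(X(\cC_N+x)-X(\cC_N))$. Let the disc of radius $r_0$ about the origin contain all the rescaled circles used in $\cO$. Let $\mathcal N$ be the difference of the averages of $\Phi$ over the circles of radii $H/2$ and $r_0$ about the origin. The Gaussian integrand is $e^{i\sqrt2j\mathcal N}$ times a variable independent of $\mathcal N$, and
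\[
\E e^{i\sqrt2j\mathcal N}=e^{-j^2\log(H/2r_0)}\le2r_0/H.
\]
The functions $\tilde a_i$ do not depend on $H$, so Lemma \ref{upper}(i) gives \eqref{eq:decorrelation}.

\textbf{Non-resonant indices}

Suppose that there are $p\ge1$ non-resonant indices, and fix a $2k$-tuple $(f_i,f_i')$ in $\E\,\cO\overline{\cO^x}$. We show that its contribution is $O(N^{-4k-c})$ for some $c>0$. Constants may now depend on $H$.

Condition \eqref{eq:good} places $O(n^{2/3})$ perturbed positions in a box with sides at most $n$. By Fourier inversion, its probability over the noise is a superposition of exponentials of the increments, with frequencies in $[-\tau,\tau]$ and total variation $N^{o(1)}$. Insert also the Fourier integrals of the functions $a_i$. It then suffices to bound, uniformly in the frequencies, one expectation of the form $\E Fe^S$.

For each non-resonant $i$, separate from $e^S$ the factor $e^{i\lambda_i(X(f_i)-X(f_i'))}$, and replace $\lambda_i$ in it by a complex variable $w_i$. This defines an entire function $\Psi$ of $p$ variables. By \eqref{eq:lattice}, $\abs\Psi$ is $\sqrt2$-periodic in each of them. Taking absolute values inside the expectation and using Theorem \ref{bounds}, we get, for bounded $\Im w_i$,
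\begin{equation}\label{eq:trivial}
\log\abs{\Psi(w)}\le-k\gamma^2n+n\sum_i(\Im w_i)^2+O(1).
\end{equation}
Here the covariances between different chains, and those with the macroscopic term, are bounded.

Suppose now that $\Re w_i=\pm\lambda_0$ for all non-resonant $i$. Then condition (B) holds. Along the chains of $f_i$ and $f_i'$, the coefficients have imaginary parts of modulus at least $\lambda_0-2\tau\ge0.4$. So Theorem \ref{bounds} improves \eqref{eq:trivial} by $0.16\,pn$. By periodicity, we may assume that $\lambda_i\in[\lambda_0,\sqrt2-\lambda_0]$, and the improvement holds whenever every $w_i$ lies on a vertical side of the rectangle
\[
[\lambda_0,\sqrt2-\lambda_0]\times[-y_0,y_0].
\]

Let $w_i$ be the exit points from this rectangle of independent planar Brownian motions started at $\lambda_i$. Fix $y_0$ so large that all of them lie on the vertical sides with probability at least $3/4$. We have
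\[
\E(\Im w_i)^2=\operatorname{Var}(\Re w_i)\le(0.2\sqrt2)^2=0.08.
\]
Since $\log\abs\Psi$ is subharmonic in each variable,
\[
\log\abs{\Psi(\lambda)}\le\E\log\abs{\Psi(w)}\le-k\gamma^2n+(0.08-0.12)pn+O(1).
\]
As $e^{-k\gamma^2n}=N^{-4k+o(1)}$, this is the required bound. Summing over the $O(N^{4k})$ tuples proves \eqref{eq:decorrelation}, and with it Proposition \ref{correlations}.

\section{Exponential moments: proof of Theorem \ref{bounds}}\label{sec:szego}

For a smooth, compactly supported, complex function $\mu$ with zero integral, put
\[
X(\mu)=\sqrt2\pi\int\tilde h\mu,\qquad\phi_\mu=-\frac1{\sqrt2}\log\abs{\cdot}*\mu,\qquad\cE(\mu)=\frac1\pi\int\nabla\phi_\mu\cdot\nabla\phi_\mu .
\]
Thus $\cE(\mu)=-\iint\log\abs{x-y}\mu(x)\mu(y)\,dx\,dy$.

Let $\mathcal Z$ be a nonempty set of at most $M$ points. Put $\rho_r=r+\operatorname{dist}(\cdot,\mathcal Z)$ and $\rho=\rho_\ell$, where $\ell\geq1$. Define
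\[
\sm(x,y)=\rho(x)+\rho(y)+\abs{x-y},\qquad\omega(x,y)=\frac{\sm(x,y)^2}{\rho(x)\rho(y)}.
\]
A function $\phi$ \textit{has scale $r$} if $\abs{\nabla\phi}\le M\rho_r^{-1}$ and $\abs{\nabla^2\phi}\le M\rho_r^{-15/8}$. It is \textit{tame} if
\[
\abs{\Im\phi(x)-\Im\phi(y)}\le M+\tfrac13\log\omega(x,y)\quad\text{for all }x,y.
\]

\begin{theorem}\label{szego}
Let $r\ge\ell\ge\ell_0(M)$. Assume that $\phi_\mu$ has scale $\ell$, that $\phi_{\mu'}$ has scale $r$, and that $\phi_\mu$ and $\phi_{\mu+\mu'}$ are tame. Let $b$ be a finitely supported function on the edges, with $\abs{b_e}\le\rho(x_e)^{-2}$. Then
\[
\E e^{X(\mu+\mu')+\sum b_e\I_e}=\E e^{X(\mu)+\sum b_e\I_e}\cdot\exp\Bigl(\tfrac12\cE(\mu+\mu')-\tfrac12\cE(\mu)+O(r^{-1/4})\Bigr).
\]
\end{theorem}

We write the left side as a determinant and compute its variation from the inverse of a perturbed Kasteleyn matrix near the diagonal. This scheme is due to Dub\'edat \cite{Dubedat} in the isoradial setting.

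\subsection{The perturbed Kasteleyn matrix}

For $\phi\in C_c^\infty$, put $\ba=(\partial_2\phi,-\partial_1\phi)$, and let $A_\phi(x,y)$ be the integral of $\ba$ along the segment from $x$ to $y$. Summation by parts and Stokes' theorem give
\[
H(\phi):=\sum_eA_\phi(x_e,y_e)(\I_e-\E\I_e)=-\int\tilde h\,\Delta\phi.
\]
Let $K'$ be obtained from $K$ by multiplying the weight of $e$ by $\exp(A_\phi(x_e,y_e)+b_e)$, and put $V=K'-K$. By \eqref{eq:kenyon},
\begin{equation}\label{eq:determinant}
\E\exp\Bigl(\sum_e(A_\phi(x_e,y_e)+b_e)\I_e\Bigr)=\det(I+VG).
\end{equation}
Assume that $\phi$ is tame and has scale $\ell$. We construct an inverse of $K'$.

View the kernels as block matrices indexed by $\Gamma$, with $K(\xi)=\sum_vK(x,x+v)e^{i\xi\cdot v}$. Let $Q$ be the finite-range kernel whose symbol is the adjugate of $K(\xi)$, and write $P(\xi)=\sum_vp(v)e^{i\xi\cdot v}$. For a function $F$ on the torus, put $\check F(x)=\int e^{i\xi\cdot x}F(\xi)\,d\xi/4\pi^2$. Take smooth functions $\chi_++\chi_-=1$ with $\chi_\pm=1$ near $\pm\xi_0$. Put $g_\pm=(\chi_\pm/P)^\vee$ and $g=g_++g_-$, so that $G=Qg$. A dyadic decomposition around $\pm\xi_0$ gives $\abs{g_\pm(x)}\le C\jp x^{-1}$.

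For a complex vector $\eta$, which will be a value of $\nabla\phi$, let $\ba=(\eta_2,-\eta_1)$ and
\[
\mathsf D_\pm=-i(\ba\pm i\eta)\cdot\nabla_\xi=-i(\eta_2\pm i\eta_1)(\partial_1\pm i\partial_2).
\]
By \eqref{eq:coordinates} and the symmetry $P(-\xi)=\overline{P(\xi)}$, the function $\mathsf D_\pm P$ vanishes at $\pm\xi_0$. Thus $\chi_\pm\mathsf D_\pm P/P$ is bounded, and the same decomposition shows that its transform $q_\pm^\eta$ is $O(\abs\eta\jp x^{-2})$. This gain of one power is what makes the following approximate inverse work. Define
\[
g^\circ(x,y)=\sum_\pm e^{\pm i(\phi(x)-\phi(y))}g_\pm(x-y),\qquad\sk(x,y)=\frac{\omega(x,y)^{1/3}}{\jp{x-y}}.
\]
Tameness gives $\abs{g^\circ}\le C\sk$. Put $Q'(x,y)=Q(x,y)e^{A_\phi(x,y)}$ and $E=K'Q'g^\circ-I$.

For bounded $v$ we have $A_\phi(x,x+v)=\ba(x)\cdot v+O(\rho(x)^{-15/8})$. So the finite-range kernel $K'Q'$ has entries $p(v)(1+\ba(x)\cdot v)I+O(\rho(x)^{-15/8})$. Expanding $\phi(x+v)$ as well, we obtain
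\[
K'Q'g^\circ(x,y)=\sum_\pm e^{\pm i(\phi(x)-\phi(y))}\bigl(\check\chi_\pm+q_\pm^{\nabla\phi(x)}\bigr)(x-y)\,I+O\bigl(\rho(x)^{-15/8}\sk(x,y)\bigr).
\]
The functions $\check\chi_\pm$ decay rapidly and add up to $\delta_0$. Therefore
\begin{equation}\label{eq:Ebound}
\abs{E(x,y)}\le C\sk(x,y)\bigl(\rho(x)^{-1}\jp{x-y}^{-1}+\rho(x)^{-15/8}\bigr).
\end{equation}
For $\abs{x-y}\le\rho(y)/2$ and $\eta=\nabla\phi(y)$, we have more precisely
\begin{equation}\label{eq:Elocal}
E(x,y)=e_\eta(x-y)I+O\bigl(\rho(y)^{-15/8}\jp{x-y}^{-1}\bigr),
\end{equation}
where $e_\eta(x)=\sum_\pm\bigl(q_\pm^\eta(x)\pm i(\eta\cdot x)\check\chi_\pm(x)\bigr)$.

\begin{lemma}\label{threeG}
We have $\sum_z\sk(x,z)\abs{E(z,y)}\le C\sk(x,y)\bigl(\rho(x)^{-1/4}+\rho(y)^{-1/4}\bigr)$.
\end{lemma}

\begin{proof}
Put $\kappa=\jp{x-z}\jp{z-y}/\jp{x-y}$ and $d=\min(\jp{x-z},\jp{z-y})$, so that $\kappa\ge d/2$. We claim that
\[
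\sm(x,z)\sm(z,y)\le C\sm(x,y)(\rho(z)+\kappa).
\]
If $\abs{x-z}\le\rho(z)/2$, then $\sm(x,z)\le C\rho(z)$ and $\sm(z,y)\le C\sm(x,y)$. The case $\abs{y-z}\le\rho(z)/2$ is symmetric. Otherwise the left side is at most $C\abs{x-z}\abs{z-y}$. This proves the claim, and hence
\[
\frac{\sk(x,z)\sk(z,y)}{\sk(x,y)}\le\frac C\kappa\Bigl(1+\frac\kappa{\rho(z)}\Bigr)^{2/3}\le\frac Cd\Bigl(1+\frac d{\rho(z)}\Bigr)^{2/3}.
\]
By \eqref{eq:Ebound}, it remains to sum the monomials $d^{-a}\rho(z)^{-b}$ with $(a,b)$ equal to $(2,1)$, $(4/3,5/3)$, $(1,15/8)$ and $(1/3,61/24)$. In each case $a$, $b$ and $a+b-2$ exceed $1/4$. Splitting at $\abs{z-y}=\rho(y)/2$, we get $\sum_z\jp{z-y}^{-a}\rho(z)^{-b}\le C\rho(y)^{-1/4}$, and likewise with $x$ in place of $y$.
\end{proof}

For $\ell\ge\ell_0(M)$, the lemma shows that $\tilde g=\sum_{j\ge0}g^\circ(-E)^j$ converges and is $O(\sk)$. The kernel $G'=Q'\tilde g$ satisfies $K'G'=I$, and its columns tend to zero at infinity.

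The columns of $G'-G+GVG'$ are annihilated by $K$. Their Fourier transforms are therefore supported at $\pm\xi_0$. Since they tend to zero, they vanish. It follows that $(I+VG)(I-VG')=I$ and $G(I+VG)^{-1}=G'$. Thus the determinant \eqref{eq:determinant} is nonzero, and its logarithmic derivative with respect to the coefficient of $\I_e$, $e=wb$, is
\[
p_e'=K'(e)G'(b,w).
\]

\subsection{The mean current: proof of Theorem \ref{szego}}

Fix $y$, and put $\eta=\nabla\phi(y)$ and $\rho_y=\rho(y)$. We claim that for bounded $v$
\begin{equation}\label{eq:diagonal}
\tilde g(y+v,y)=\Bigl(g(v)+\sum_\pm\pm i(\eta\cdot v)g_\pm(v)-(g*e_\eta)(v)\Bigr)I+O(\rho_y^{-5/4}).
\end{equation}
Write $\tilde g=g^\circ-g^\circ E+(\tilde gE)E$. The term $g^\circ$ gives the first two terms of \eqref{eq:diagonal}. In the two products, let $z$ be the last variable of summation. If $\abs{z-y}>\rho_y/2$, then $\rho(z)\le3\abs{z-y}$, and \eqref{eq:Ebound} gives
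\[
\sk(y,z)\abs{E(z,y)}\le C\rho_y^{-4/3}\rho(z)^{-61/24}.
\]
These points contribute $O(\rho_y^{-4/3})$. If $\abs{z-y}\le\rho_y/2$, then $g^\circ(y+v,z)=g(y+v-z)+O(\rho_y^{-1})$. By \eqref{eq:Elocal}, these points contribute $(g*e_\eta)(v)+O(\rho_y^{-15/8}\log\rho_y)$ to $g^\circ E$. By Lemma \ref{threeG}, their contribution to $(\tilde gE)E$ is at most $C\rho_y^{-1/4}\sum_z\sk(y,z)\abs{E(z,y)}\le C\rho_y^{-5/4}$. This proves \eqref{eq:diagonal}. In particular, $p'_e-\E\I_e=O(1/\rho(x_e))$.

Consider the current
\[
J(y)=\sum_{e:\,x_e=y}(p_e'-\E\I_e)(y_e-x_e).
\]
Put $D_l=-i\partial/\partial\xi_l$. Jacobi's formula $\operatorname{tr}(D_lK\cdot Q)=D_lP$ and \eqref{eq:diagonal} show that, up to $O(\rho_y^{-5/4})$, the coordinate $J_l(y)$ equals
\begin{multline*}
\sum_vv_lp(v)\Bigl(\sum_\pm(\ba\pm i\eta)\cdot v\;g_\pm(v)-(g*e_\eta)(v)\Bigr)\\
=\sum_\pm\int\Bigl(\chi_\pm D_l\frac{\mathsf D_\pm P}P\pm(\eta\cdot\nabla\chi_\pm)\frac{D_lP}P\Bigr)\frac{d\xi}{4\pi^2}.
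\end{multline*}
On the support of $\chi_\pm$, the function $\mathsf D_\pm P/P$ is bounded and has an integrable gradient, so we may integrate by parts. Since $\nabla\chi_-=-\nabla\chi_+$ and $\mathsf D_+-\mathsf D_-=2\eta\cdot\nabla$, the result is
\[
\frac{2i}{4\pi^2}\int\frac{\partial_l\chi_+\,(\eta\cdot\nabla P)-(\eta\cdot\nabla\chi_+)\,\partial_lP}P\,d\xi=\frac{i\,\ba_l}{2\pi^2}\int d\chi_+\wedge\frac{dP}P.
\]
By Stokes' theorem and \eqref{eq:coordinates}, the last integral equals $-2\pi i$. We conclude that
\[
J(y)=\ba(y)/\pi+O(\rho(y)^{-5/4}).
\]

Let $\psi\in C_c^\infty$ have scale $r$. The derivative of $\log\E e^{H(\phi)+\sum b_e\I_e}$ in the direction $\psi$ is
\[
\sum_eA_\psi(x_e,y_e)(p_e'-\E\I_e)=\frac1\pi\int\nabla\psi\cdot\nabla\phi+O\Bigl(\sum_{y\in\Gamma}\rho_r(y)^{-1}\rho(y)^{-5/4}\Bigr),
\]
and the error is $O(r^{-1/4})$. Tameness is a convex condition, so we can integrate from $\phi$ to $\phi+\psi$. This proves Theorem \ref{szego} for compactly supported potentials.

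In general, $\nabla^j\phi_\mu=O(\abs x^{-1-j})$ at infinity. Cut off both potentials smoothly at a radius $r'\to\infty$. The hypotheses persist with $M+1$ in place of $M$. The variable $X(\mu)$ changes by the integral of $\tilde h$ against a function with zero integral, of size $O(r'^{-3})$, supported in a disc of radius $O(r')$. This change is bounded, because $h$ has bounded increments. It tends to zero in $L^2$, because \eqref{eq:kenyon} gives $\operatorname{Cov}(\I_e,\I_{e'})=O(\jp{x_e-x_{e'}}^{-2})$, and hence $\E\abs{h(f)-h(f')}^2\le C\jp{f-f'}$. Bounded convergence completes the proof of Theorem \ref{szego}.

\subsection{Circle averages: proof of Theorem \ref{bounds} and Lemma \ref{clt}}\label{sec:circles}

Take $\mathcal Z=\{z_i\}$ and a large constant $\ell$, and put $\rho^i=\ell+\abs{\cdot-z_i}$. In the $i$-th chain, replace each circle of radius less than $\ell$ by the circle of radius $\ell$ about $z_i$. This changes $S$ by a bounded local function, whose exponential we include in $F$. For $e^t\ge\ell$, write the modified $S_t$ and $S-S_t$ as $X(\mu)$ and $X(\mu')$. We check the hypotheses of Theorem \ref{szego} with a constant that does not depend on $\ell$.

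Let a circle of radius $e^s$ surround $z_i$. Its potential is $e^{-s}$-Lipschitz, and it is a logarithm outside the circle. After smoothing, the gradient is $O((e^s+\abs{x-z_i})^{-1})$ and the Hessian is $O((e^s+\abs{x-z_i})^{-15/8})$. For the difference between this circle and a smaller one of the chain, the derivatives of order $j\geq0$ are $O(e^s\abs{x-z_i}^{-1-j})$ when $\abs{x-z_i}\ge4e^s$. Summing geometric series, we see that $\phi_\mu$ has scale $\ell$ and $\phi_{\mu'}$ has scale $e^t$. The macroscopic part of the potential is bounded and has scale $N$.

If $\abs{\nabla\varphi}\le1/\rho^i$, then integration along a ray and an arc gives
\[
\abs{\varphi(x)-\varphi(y)}\le\pi+\abs[\big]{\log(\rho^i(x)/\rho^i(y))}\le\pi+\log\omega(x,y).
\]
For small $c_0$, this proves tameness in case (A).

In case (B), let $\phi_i$ be the potential of the $i$-th chain, truncated or not. It is bounded outside the disc of radius $N/3M$ about $z_i$. The part of $\Im\phi_i$ that comes from $\lambda_i$ is a truncated logarithm with coefficient $\abs{\lambda_i}/\sqrt2\le0.3$, up to a bounded error. The rest has gradient $O(c_0/\rho^i)$, with an absolute constant. Hence, for small $c_0$,
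\[
\abs{\Im\phi_i(x)-\Im\phi_i(y)}\le\frac13\abs[\Big]{\log\frac{\min(\rho^i(x),N)}{\min(\rho^i(y),N)}}+O(1).
\]
At most one index gives an unbounded term, unless $x$ and $y$ lie in different discs. In that case $\sm(x,y)\ge N/3M$, and the two terms add up to at most $\frac13\log\omega(x,y)+O(1)$. Tameness follows.

Fix $\ell=\ell_0$. The function $F$ depends on a bounded number of edges. For a small constant $\epsilon$, it is therefore a linear combination, with bounded coefficients, of the functions $e^{\sum b_e\I_e}$ with $b_e\in\{0,\epsilon\}$ on these edges. Apply Theorem \ref{szego} to each of them, with the pairs $(0,\mu)$ and $(\mu,\mu')$. This proves the upper bounds of Theorem \ref{bounds}, with the energies of the smoothed circles in the denominators.

Consider two circles, the larger of radius $e^s$. Smoothing and replacing them moves mass by a distance $O(e^{7s/8})$, so it changes their mutual energy by $O(e^{-s/8})$. Summing over the pairs, we find that $\cE(\mu)$ changes by $O(1)$, and that $\cE(\mu+\mu')-\cE(\mu)$ changes by $O(e^{-t/9})$. For $e^t<\ell$, the second bound of the theorem follows from the first. In the real case $F$ is bounded below, and we take $b=0$. Theorem \ref{bounds} is proved.

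For Lemma \ref{clt}, let $\sigma_D$ be the uniform probability measure on $ND$, convolved with a bump of radius one. The potential of $\sigma_D-\sigma_{\cC_N}$ has Hessian $O(N^{-2}\log N)$ on $N\D$, and it has scale $N$. Theorem \ref{szego}, with $\ell=r=N$, gives the joint convergence of the Laplace transforms of $X(\sigma_D-\sigma_{\cC_N})$ and $\Phi_N$. Finally, $\bar X_N-\sqrt2\pi\int\tilde h\,d\sigma_D$ is an average over $ND$ of bounded, centred, local functions. By mixing, it tends to zero in $L^2$. Lemma \ref{clt} follows.

\section{Brownian motion below a barrier: proof of Lemma \ref{ballot}}\label{sec:brownian}

These estimates are variants of those of Bramson \cite{Bramson}. For $l\ge1$, put
\[
F_l(s)=(l+s)^{2/5}+(l+T-s)^{2/5}-(l+T)^{2/5}-l^{2/5}.
\]
This function vanishes at both ends, and it satisfies
\[
F_l+l^{2/5}\ge\tfrac12(l+d)^{2/5},\qquad\int_0^T F_l'^2\le Cl^{-1/5},\qquad\int_0^T\abs{F_l''}\sqrt d\le Cl^{-1/10}.
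\]

Let $Y$ be a Brownian bridge from $v>0$ to $v'>0$, with $vv'\le T$, and let $\bar Y$ be its chord. Fix $c\in\R$. By the Cameron--Martin formula, the law of $Y+cF_l$ has density
\[
\exp\Bigl(-c\int F_l''(Y-\bar Y)-\frac{c^2}2\int F_l'^2\Bigr)
\]
with respect to the law of $Y$. The event $\{Y\ge0\}$ has probability $1-e^{-2vv'/T}$. Given this event, $Y$ is the norm of a three-dimensional Brownian bridge between points of norms $v$ and $v'$, with a random angle between them. Hence $\abs{Y-\bar Y}\le\abs{Y^0}+2\sqrt d$, where $Y^0$ is a three-dimensional bridge from $0$ to $0$. By Jensen's inequality, the density is then $1+O(l^{-1/10})$ in $L^2$ of the conditional law. Consequently,
\begin{equation}\label{eq:bridge}
\P(Y+cF_l\ge0)=\bigl(1+O(l^{-1/10})\bigr)\bigl(1-e^{-2vv'/T}\bigr).
\end{equation}

Suppose first that the barrier in (a) and (b) is imposed at all times, with any fixed constant in place of $3$. Take $l=1$. Then \eqref{eq:bridge} is at most $Cvv'/T$, a bound that is trivial when $vv'>T$. Integration over $B_T$ gives (a). For (b), the Cauchy--Schwarz inequality reduces us to the conditional law above, with bounded $v$ and $v'$. Each half of a three-dimensional bridge with bounded endpoints has bounded density with respect to Brownian motion. The norm of three-dimensional Brownian motion is $s^{1/2+o(1)}$ almost surely, by the Dvoretzky--Erd\H os test and the law of the iterated logarithm. This gives (b).

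Now let the barrier be imposed on a $u$-dense set. The path $B$ is the sum of its linear interpolation on this set and of independent bridges over the gaps, and $\mathcal B$ depends only on the interpolation. A bridge of length $\Delta$ exceeds $x+\Delta$ in modulus with probability at most $2e^{-2(x+\Delta)}$, and the same bound holds for shorter bridges. Summing over the gaps, we see that the bridges stay below $x+u+d^{2/5}$ except with probability $Ce^{-2x}$. Since $d^{2/5}$ is concave, $\mathcal B$ then implies $B\le2u+x+4d^{2/5}$ at all times. A fixed large $x$ gives (a). Letting $L\to\infty$ and then $x\to\infty$ gives (b).

For (c), work on $[q,T-q]$ with $l=q$. The event in question contains the event that the bridge stays below $-8(F_q+q^{2/5})$ at all times. The gaps of $\cT$ are $O(d^{1/3})$, so the bridges over the gaps stay below $d^{2/5}$ with probability tending to one as $q\to\infty$. When they do, the event implies the barrier $10(F_q+q^{2/5})$ at all times. Since $q^{2/5}=o(\min(v,v'))$, formula \eqref{eq:bridge} gives (c).

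For (d), extend $\cT'$ by the points $q+2,q+4,\dots,T$, where $T$ is large. Given $B_q\le u$, the reflection principle shows that the event $\{B\le u+1\text{ on }[q,T],\ B_T\ge u\}$ has probability asymptotic to $(u+1-B_q)(2\pi)^{-1/2}T^{-3/2}$ as $T\to\infty$. Part (a) and Fatou's lemma now give (d). Lemma \ref{ballot} is proved.

\end{document}
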